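\documentclass[12pt]{amsart}
\usepackage{amsmath, amssymb, amsthm}
\usepackage{hyperref}
\usepackage{geometry}
\usepackage{float}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sch}{\mathcal{S}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\pr}{\partial}

\title[Non-Uniqueness of the Helicoid in $\R^4$]{Non-Uniqueness of the Helicoid and Failure of the Lamination Theorem in $\R^4$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
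A complete, properly embedded minimal surface in $\R^3$ that is diffeomorphic to $\R^2$ is a plane or a helicoid (Meeks--Rosenberg). Sequences of such surfaces with unbounded curvature degenerate to a foliation by parallel planes, and the curvature concentrates on a curve (Colding--Minicozzi). We show that the analogues of both theorems for hypersurfaces are false in $\R^{n+1}$ for every $n\geq3$.

For each $n\geq3$ we construct uncountably many pairwise non-similar complete, properly embedded minimal hypersurfaces of $\R^{n+1}$ that are diffeomorphic to $\R^n$ and do not split off a line.

In $\R^4$ we construct a second family, again diffeomorphic to $\R^3$, whose curvature concentrates on a \emph{hypersurface}, the cylinder $S^1\times\R^2$. On the two sides of the cylinder the rescaled family converges to two different foliations by hyperplanes, which meet at any prescribed angle. At the scale of the curvature the limit is the product of a line with Scherk's doubly periodic surface, which has infinite genus.
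\end{abstract}

\maketitle

\section{Introduction}

Embedded minimal disks in $\R^3$ are governed by the helicoid. Colding and Minicozzi \cite{ColdingMinicozzi} considered embedded minimal disks with boundaries on spheres whose radii tend to infinity. Their lamination theorem says that if the curvature blows up in a fixed ball, then a subsequence converges to a foliation by parallel planes, away from one Lipschitz curve along which the curvature blows up. Meeks \cite{Meeks} showed that this curve is a line orthogonal to the planes. Building on the lamination theorem, Meeks and Rosenberg \cite{MeeksRosenberg} proved that a complete, properly embedded minimal surface diffeomorphic to $\R^2$ is a plane or a helicoid.

Much less is known in higher dimensions. Tsai, Tsui, Wan and Wang \cite{TTWW} studied the ruled helicoids $H_k\subset\R^{2k+1}$, which are properly embedded and diffeomorphic to $\R^{k+1}$, and decided which of them are stable and which minimize area. These have codimension $k$. In codimension one, the ruled construction gives no smooth non-flat example other than the product of the classical helicoid with a Euclidean space \cite{BarbosaDajczerJorge}, and the helicoidal hypersurfaces of Choe and Hoppe \cite{ChoeHoppe} are singular along their axes. For $n\geq8$ there are also the entire graphs of Bombieri, De Giorgi and Giusti \cite{BDG}. On the structural side, several parts of the three-dimensional theory have recently been extended to higher dimensions under additional hypotheses. These include volume bounds for submanifolds with sublinear height \cite{CMconfined}, chord--arc estimates for disks with bounded curvature \cite{AM1}, and properness and half-space theorems in $\R^4$ \cite{AMT,AM2}. As far as we know, the hyperplane and the product of the helicoid with a line have been the only known complete, properly embedded minimal hypersurfaces of $\R^4$ diffeomorphic to $\R^3$.

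This leaves two basic questions: whether the helicoid is still unique in $\R^4$, and whether it still models every degeneration there. We answer both in the negative. Write points of $\R^{n+1}=\C\times\R\times\R^{n-2}$ as $(\zeta,s,x)$, and consider the screw motions
\[
 \sigma_t(\zeta,s,x)=(e^{it}\zeta,\,s+t,\,x),\qquad t\in\R .
\]
They preserve $H_1\times\R^{n-2}$, where $H_1=\{\im(e^{-is}\zeta)=0\}\subset\C\times\R$ is the classical helicoid. We say that a hypersurface \emph{splits off a line} if it is invariant under all translations in some direction.

Our first theorem concerns uniqueness.

\begin{theorem}\label{thm:nonuniqueness}
For every $n\geq3$, there are uncountably many pairwise non-similar complete, properly embedded minimal hypersurfaces in $\R^{n+1}$ that are diffeomorphic to $\R^n$ and do not split off a line. They have bounded curvature and are invariant under the screw motions $\sigma_t$.
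\end{theorem}

These hypersurfaces bifurcate from $H_1\times\R^{n-2}$. The cause is the instability of $H_1$: multiplying an unstable mode by a periodic function of $x$ produces a bounded Jacobi field on the product. This way of obtaining new entire solutions from an unstable solution in fewer variables goes back, for semilinear equations, to Dancer \cite{Dancer}.

The examples of Theorem~\ref{thm:nonuniqueness} still resemble the helicoid, so one might hope that the lamination theorem survives. Our main theorem shows that it does not. For $\alpha\in(0,\pi/2]$, let
\begin{equation}\label{eq:scherk-intro}
 \Sch_\alpha=\bigl\{(\rho,s,x)\in\R^3:\ \sin(x\csc\alpha)+e^{\rho}\sin(s+x\cot\alpha)=0\bigr\}
\end{equation}
be Scherk's doubly periodic minimal surface with angle $\alpha$. We say that hypersurfaces \emph{converge to a foliation} by parallel hyperplanes in an open set if the following holds on each compact subset: they become dense, their tangent spaces converge uniformly to those of the leaves, and their second fundamental forms converge uniformly to zero.

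\begin{theorem}\label{thm:main}
Let $\alpha\in(0,\pi/2]$. For every sufficiently large $d$, there is a complete, properly embedded minimal hypersurface $\Sigma_d\subset\R^4$ that is diffeomorphic to $\R^3$ and invariant under the screw motions $\sigma_t$. The curvature of $\Sigma_d$ is bounded independently of $d$, and the following hold as $d\to\infty$.
\begin{enumerate}
\item The translates $\Sigma_d-(d,0,0)$ converge smoothly, with multiplicity one, to the product of $\Sch_\alpha$ with a line.
\item In $\{|\zeta|<1\}$, the rescalings $d^{-1}\Sigma_d$ converge to the foliation by the hyperplanes $\{x=c\}$. In $\{|\zeta|>1\}$, they converge to the foliation by the hyperplanes $\{s\sin\alpha+x\cos\alpha=c\}$.
\item The curvature of $d^{-1}\Sigma_d$ blows up in every neighborhood of every point of the cylinder $\{|\zeta|=1\}=S^1\times\R^2$.
\end{enumerate}
\end{theorem}

Here is the geometry of $\Sigma_d$. Inside the cylinder $\{|\zeta|=d\}$ it is close to a stack of parallel hyperplanes. Outside it is close to a tilted copy of $H_1\times\R$. The two systems of sheets cross at the angle $\alpha$ and are joined by Scherk's surface, which plays the role of a twist grain boundary, as in the work of Kamien and Lubensky on layered media \cite{KamienLubensky}. Scherk's surface has infinitely many handles. However, one trip around the cylinder translates it by a period, and after this identification the inner sheets cap off all of the remaining loops. This is why $\Sigma_d$ is diffeomorphic to $\R^3$.

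The proof starts from an approximate solution given by the single formula \eqref{eq:fd}, from which the topology can be read off. We perturb it to an exact solution. As in Kapouleas's desingularizations along circles \cite{Kapouleas}, a one-dimensional obstruction is removed by a balancing parameter, which here is the spacing of the inner sheets.

Table~\ref{tab:comparison} compares the two dimensions.

\begin{table}[H]
\centering
\renewcommand{\arraystretch}{1.2}
\begin{tabular}{lcc}
\hline
 & \textbf{In $\R^3$} & \textbf{In $\R^4$}\\
\hline
Similarity classes & two & uncountably many\\
\hline
Curvature blow-up set & codimension two & can have codimension one\\
\hline
Limit off that set & one foliation & can be two transverse foliations\\
\hline
Limit at the curvature scale & simply connected & can be $\Sch_\alpha\times\R$\\
\hline
\end{tabular}
\caption{Complete, properly embedded minimal hypersurfaces diffeomorphic to a Euclidean space}
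\label{tab:comparison}
\end{table}

Taking products with $\R^{n-3}$ gives the following.

\begin{corollary}
For every $n\geq3$, there is a sequence of complete, properly embedded minimal hypersurfaces in $\R^{n+1}$, each diffeomorphic to $\R^n$, whose curvature blows up exactly on $S^1\times\R^{n-1}$. Away from this set the sequence converges to a foliation, which does not extend to a lamination across any point of the set.
\end{corollary}

We do not know whether the two families belong to one connected family, and our examples do not decide whether the one-sided curvature estimate of \cite{ColdingMinicozzi} holds in $\R^4$.

Section~\ref{sec:reduction} reduces both constructions to a Fredholm problem for equivariant functions. Section~\ref{sec:bifurcation} proves Theorem~\ref{thm:nonuniqueness}. Section~\ref{sec:approximate} studies Scherk's surface and defines the approximate solutions, Section~\ref{sec:exact} perturbs them to minimal hypersurfaces, and Section~\ref{sec:limits} completes the proof of Theorem~\ref{thm:main}.

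\section{Reduction to a Fredholm problem for screw-invariant hypersurfaces}\label{sec:reduction}

Throughout the paper,
\[
 r=|\zeta|,\qquad h=\sqrt{1+r^2},\qquad D_\ell(\zeta,s,x)=\bigl(\zeta,s,(1+\ell)x\bigr).
\]
Let $\mathcal I$ be the group of isometries
\[
 (\zeta,s,x)\longmapsto\bigl(O\zeta,\ \pm s+c_0,\ \pm x_1+c_1,\ \ldots,\ \pm x_{n-2}+c_{n-2}\bigr),\qquad O\in O(2).
\]
For $|\ell|<1$, the stretch $D_\ell$ normalizes $\mathcal I$ and commutes with every $\sigma_t$.

\begin{definition}\label{def:model}
A \emph{model} consists of a smooth function $f$ on $\R^{n+1}$, a subgroup $G\subset\mathcal I$ containing all $\sigma_t$, and a homomorphism $\varepsilon:G\to\{\pm1\}$, such that:
\begin{enumerate}
\item $f$ and each of its derivatives are bounded, and $|\nabla f|$ has a positive lower bound on $M=f^{-1}(0)$;
\item $f\circ\gamma=\varepsilon(\gamma)f$ for every $\gamma\in G$.
\end{enumerate}
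A family of models is \emph{uniform} if the bounds in (1) are common to all of its members.
\end{definition}

Let $\nu=\nabla f/|\nabla f|$, and let $A$ be the second fundamental form of $M$. We write the mean curvature vector as $H\nu$, so that $\Delta_M$ applied to the position vector is $H\nu$. Define
\begin{align*}
 X&=\{\phi\in C^{2,1/2}(M):\phi\circ\gamma=\varepsilon(\gamma)\phi\ \text{ for all }\gamma\in G\},\\
 Y&=\{\phi\in C^{0,1/2}(M):\phi\circ\gamma=\varepsilon(\gamma)\phi\ \text{ for all }\gamma\in G\},
\end{align*}
with the usual unweighted norms. Let $Z$ be the set of points fixed by some $\gamma\in G$ with $\varepsilon(\gamma)=-1$. Then $Z\subset M$, and every function in $Y$ vanishes on $Z$. For $\phi\in X$ and $|\ell|<1$, set
\[
 \Sigma(\phi,\ell)=D_\ell\bigl(\{p+\phi(p)\nu(p):p\in M\}\bigr).
\]

\begin{lemma}\label{lem:graph}
For each uniform family of models there is $\delta>0$ with the following property. If $\|\phi\|_X+|\ell|<\delta$, then $\Sigma(\phi,\ell)$ is complete, properly embedded, diffeomorphic to $M$, and invariant under $D_\ell GD_\ell^{-1}$. Its mean curvature, pulled back to $M$, is an element $\Phi(\phi,\ell)$ of $Y$. The map $\Phi$ is smooth, its first two derivatives are uniformly bounded, and
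\begin{equation}\label{eq:linearization}
 D\Phi(0,0)(\phi,\ell)=J\phi+\ell g,\qquad J=\Delta_M+|A|^2 .
\end{equation}
Here $g=\pr_\ell\Phi(0,0)$ is a universal smooth function of $\nu$ and $A$.
\end{lemma}

\begin{proof}
By Definition~\ref{def:model}(1), the intersection of $M$ with a ball of fixed radius about any of its points is a single graph, with uniformly bounded derivatives. Hence $M$ has a tubular neighborhood of uniform width. A normal graph with small $C^1$ norm is therefore a closed embedded hypersurface diffeomorphic to $M$.

The mean curvature of $\Sigma(\phi,\ell)$ is a smooth function of $\ell$, of the $2$-jet of $\phi$, and of $\nu$, $A$ and $\nabla A$. This gives the smoothness of $\Phi$ and the uniform bounds. Formula \eqref{eq:linearization} is the usual first variation of the mean curvature.

Finally, $d\gamma(\nu)=\varepsilon(\gamma)\,\nu\circ\gamma$, so the graph of $\phi$ is $G$-invariant. Since $D_\ell\gamma D_\ell^{-1}$ is an isometry, it follows that $\Phi(\phi,\ell)\circ\gamma=\varepsilon(\gamma)\Phi(\phi,\ell)$.
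\end{proof}

The Schauder estimates on $M$ hold with uniform constants \cite[Chapter 6]{GT}. If $\Phi(\phi,\ell)=0$, elliptic regularity shows that $\Sigma(\phi,\ell)$ is smooth, with uniform bounds on all derivatives of its curvature.

The next lemma shows that approximate solutions of $J\phi=0$ are small wherever the model is almost flat.

\begin{definition}
Let $(f_j,G_j,\varepsilon_j)$ be a uniform sequence of models. A sequence $p_j\in M_j$ is \emph{flat} if, after each $p_j$ is replaced by a suitable point of its $G_j$-orbit:
\begin{enumerate}
\item the functions $f_j(p_j+\cdot)$ converge smoothly on compact sets to a function that has $0$ as a regular value, and the component of its zero set through the origin is a hyperplane $P$;
\item there are $z_j\in Z_j$ such that $z_j-p_j$ converges to a point of $P$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem:flat}
Let $p_j\in M_j$ be flat, and let $t_j\geq0$ be bounded. If $\phi_j\in X_j$ satisfy $\|\phi_j\|_{X_j}\leq1$ and $\sup|(J_j-t_j)\phi_j|\to0$, then $\phi_j(p_j)\to0$.
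\end{lemma}

\begin{proof}
Every subsequence has a further subsequence along which $t_j\to t$ and the translates of $\phi_j$ converge in $C^2_{\mathrm{loc}}$ to a bounded function $\phi$ on $P$. The limit satisfies $\Delta\phi=t\phi$. If $t>0$, then $\phi=0$ by the maximum principle. If $t=0$, then $\phi$ is constant by Liouville's theorem, and the constant is zero because $\phi_j(z_j)=0$.
\end{proof}

\begin{proposition}\label{prop:fredholm}
Suppose that a model has the following two properties: $G$ acts cocompactly on $M\cap\{r\leq R\}$ for each $R$, and every sequence $p_j\in M$ with $r(p_j)\to\infty$ has a flat subsequence. Then $J:X\to Y$ is Fredholm of index zero.
\end{proposition}

\begin{proof}
Fix $t\geq0$. We claim that there are $C$ and $R$ such that
\begin{equation}\label{eq:semi-fredholm}
 \|\phi\|_X\leq C\Bigl(\|(J-t)\phi\|_Y+\sup_{r\leq R}|\phi|\Bigr)\qquad\text{for all }\phi\in X .
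\end{equation}
Otherwise there are $\phi_j$ with $\|\phi_j\|_X=1$, $\|(J-t)\phi_j\|_Y\to0$ and $\sup_{r\leq j}|\phi_j|\to0$. By the Schauder estimates, $|\phi_j(p_j)|\geq c>0$ at some points $p_j$, and necessarily $r(p_j)\to\infty$. This contradicts Lemma~\ref{lem:flat}.

By cocompactness, restriction from $X$ to $C^0(M\cap\{r\leq R\})$ is a compact operator. So \eqref{eq:semi-fredholm} shows that $J-t$ has closed range and finite-dimensional kernel for every $t\geq0$. The index of a continuous family of such operators is constant.

For $t>\sup|A|^2$, the operator $J-t:C^{2,1/2}(M)\to C^{0,1/2}(M)$ is invertible, by the maximum principle and an exhaustion of $M$. By uniqueness its inverse maps $Y$ to $X$. Hence the index is zero.
\end{proof}

\section{Non-uniqueness of \texorpdfstring{$H_1\times\R^{n-2}$}{the helicoid} for every \texorpdfstring{$n\geq3$}{n>=3}}\label{sec:bifurcation}

In this section $f=h^{-1}\im(e^{-is}\zeta)$, so that $M=H_1\times\R^{n-2}$ and $|\nabla f|=1$ on $M$. In the parametrization $(u,s,x)\mapsto(ue^{is},s,x)$, we have $h=\sqrt{1+u^2}$, the induced metric is $du^2+h^2ds^2+|dx|^2$, and $|A|^2=2h^{-4}$. On functions independent of $s$,
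\begin{equation}\label{eq:J-helicoid}
 J=\mathcal H+\Delta_x,\qquad \mathcal H=\frac1h\,\pr_u\bigl(h\,\pr_u\bigr)+\frac2{h^4}.
\end{equation}

\begin{lemma}\label{lem:eigenvalue}
There are $\mu>0$ and a positive, exponentially decaying function $\psi(u)$ with $\mathcal H\psi=\mu^2\psi$. If $\lambda\geq\mu^2$ and $v$ is a nonzero bounded solution of $\mathcal Hv=\lambda v$, then $\lambda=\mu^2$ and $v$ is a multiple of $\psi$.
\end{lemma}

\begin{proof}
The operator $\mathcal H$ is self-adjoint on $L^2(h\,du)$. Its potential tends to zero, so its essential spectrum lies in $(-\infty,0]$. With $u=\sinh b$,
\[
 \int v\,\mathcal Hv\,h\,du=\int\Bigl(\frac{2v^2}{\cosh^2b}-(\pr_bv)^2\Bigr)db .
\]
For $v=1/\cosh b$ the right side equals $\int v^2\,db>0$, and it remains positive for a suitable compactly supported cutoff of $v$. The top of the spectrum is therefore a positive eigenvalue $\mu^2$. It is simple and has a positive eigenfunction $\psi$.

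If $\lambda>0$ and $c>0$ is small, then $e^{-c|u|}+\delta e^{c|u|}$ is a supersolution of $\mathcal H-\lambda$ for large $|u|$ and every $\delta>0$. Letting $\delta\to0$ shows that bounded solutions of $\mathcal Hv=\lambda v$ decay exponentially. So they are eigenfunctions, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:nonuniqueness}]
\smallskip\noindent\emph{Step 1: The symmetry group.}
Choose $a_1,\ldots,a_{n-2}>0$ with $\sum_j a_j^2=\mu^2$. For $m\in\Z$, let $R_{j,m}$ be the isometry
\[
 \zeta\mapsto\bar\zeta,\qquad s\mapsto-s,\qquad x_j\mapsto\frac{2\pi m}{a_j}-x_j,
\]
which fixes the other coordinates. It changes the sign of $f$. Let $G$ be generated by the $\sigma_t$ and the $R_{j,m}$. This defines a model. The space $X$ consists of the functions $\phi(u,x)$ that are odd in each $x_j$ about every point of $(\pi/a_j)\Z$. The set $Z$ contains all points of $M$ with $x_j\in(\pi/a_j)\Z$ for some $j$.

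Using $G$, any point can be moved to a position where $\zeta\geq0$ and $(s,x)$ lies in a fixed compact set. Moreover, $f(R+\zeta,s,x)\to-\sin s$ as $R\to\infty$, and each hyperplane $\{s=m\pi\}$ contains the point $(R,m\pi,0)\in Z$. So Proposition~\ref{prop:fredholm} applies, and $J:X\to Y$ is Fredholm of index zero.

\smallskip\noindent\emph{Step 2: Bifurcation.}
Let $\phi\in\ker J$. Its coefficient with respect to $\prod_j\sin(m_ja_jx_j)$, where all $m_j\geq1$, is a bounded solution of $\mathcal Hv=(\sum_jm_j^2a_j^2)v$. By Lemma~\ref{lem:eigenvalue}, $\ker J$ is spanned by
\[
 \phi_*=\psi(u)\prod_{j=1}^{n-2}\sin(a_jx_j).
\]
Since $D_\ell M=M$, we have $\Phi(0,\ell)=0$ for all $\ell$. By \eqref{eq:J-helicoid},
\[
 D_\phi\Phi(0,\ell)=\mathcal H+(1+\ell)^{-2}\Delta_x,
 \qquad
 \pr_\ell D_\phi\Phi(0,0)\,\phi_*=2\mu^2\phi_* .
\]
Integration by parts over $\R\times\prod_j(0,\pi/a_j)$ shows that the range of $J$ is orthogonal to $\phi_*$ with respect to $h\,du\,dx$. Thus $2\mu^2\phi_*$ is not in the range of $J$.

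These are the hypotheses of the Crandall--Rabinowitz theorem on bifurcation from a simple eigenvalue \cite[Theorem 1.7]{CR}. It gives a continuous curve $(\phi_\epsilon,\ell_\epsilon)\in X\times\R$, defined for small $|\epsilon|$, with
\[
 \Phi(\phi_\epsilon,\ell_\epsilon)=0,\qquad \ell_0=0,\qquad \|\phi_\epsilon-\epsilon\phi_*\|_X=o(\epsilon).
\]
By Lemma~\ref{lem:graph}, $\Sigma^\epsilon=\Sigma(\phi_\epsilon,\ell_\epsilon)$ is a complete, properly embedded, screw-invariant minimal hypersurface with bounded curvature, and it is diffeomorphic to $\R^n$.

Let $\mathcal A=\{\zeta=0\}$ be the axis; it is contained in $M$. For small $\epsilon\neq0$, the function $\phi_\epsilon(0,\cdot)$ is not identically zero. Since $\Sigma^\epsilon$ is a stretched normal graph in a tubular neighborhood of $M$, this means that
\begin{equation}\label{eq:axis}
 \mathcal A\not\subset\Sigma^\epsilon .
\end{equation}

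\smallskip\noindent\emph{Step 3: No line splits off.}
Let $\epsilon\neq0$ be small, and suppose that the constant vector $v=(v^\zeta,v^s,v^x)$ is everywhere tangent to $\Sigma^\epsilon$. By screw invariance, so is $(e^{it}v^\zeta,v^s,v^x)$ for every $t$. If $v^\zeta\neq0$, then the whole plane $\C\times\{0\}$ is everywhere tangent. This is impossible, because the normal of $M$ along $\mathcal A$ lies in that plane. Hence $v^\zeta=0$.

The set $\mathcal A\cap\Sigma^\epsilon$ is invariant under translations in the directions $v$ and $\pr_s$. It contains the hyperplanes $\{x_j=0\}$ of $\mathcal A$. If $v^x\neq0$, it follows that $\mathcal A\subset\Sigma^\epsilon$, contrary to \eqref{eq:axis}. So $v$ is a multiple of $\pr_s$. But $\pr_s$ is almost normal to $\Sigma^\epsilon$ where $r$ is large, and therefore $v=0$.

\smallskip\noindent\emph{Step 4: Similarity classes.}
Let $K$ be the closed convex hull of the set of points of $\Sigma^\epsilon$ where $|A|\geq\frac12\sup|A|$. For small $\epsilon$, $K$ is nonempty and lies in $\{r\leq2\}$. It is invariant under a lattice of translations of $\mathcal A$, hence by convexity under all translations of $\mathcal A$. It is also invariant under $\sigma_t$. So $K=\{r\leq r_0\}$ for some $r_0\geq0$.

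Consequently, any similarity between two of the $\Sigma^\epsilon$ preserves $\mathcal A$, and hence preserves the scale-invariant number
\[
 I(\epsilon)=\sup_{\Sigma^\epsilon}|A|\cdot\sup_{p\in\mathcal A}\dist(p,\Sigma^\epsilon).
\]
The function $I$ is continuous and $I(0)=0$. By \eqref{eq:axis}, $I(\epsilon)>0$ for small $\epsilon\neq0$. So $I$ takes uncountably many values.
\end{proof}

\section{Construction of approximate solutions in \texorpdfstring{$\R^4$}{R4}}\label{sec:approximate}

From now on $n=3$ and $\alpha\in(0,\pi/2]$ is fixed. Constants may depend on $\alpha$. Set
\[
 \kappa=\cot\alpha,\qquad k=\csc\alpha=\sqrt{1+\kappa^2},\qquad \xi=kx,\qquad \eta=-(s+\kappa x).
\]
Then $(\xi,\eta)$ are linear coordinates on the $(s,x)$-plane, and
\begin{equation}\label{eq:xi-eta}
 |\nabla\xi|=|\nabla\eta|=|\nabla\xi\wedge\nabla\eta|=k .
\end{equation}

\subsection{Scherk's surface and its Jacobi fields}

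In these coordinates, the surface \eqref{eq:scherk-intro} is
\[
 \Sch=\{F=0\}\subset\R^3,\qquad F=\sin\xi-e^\rho\sin\eta .
\]
The vectors $\nabla\xi$, $\nabla\eta$ and $\pr_\rho$ are linearly independent. So on $\Sch$, $|\nabla F|^2$ is comparable to
\[
 \cos^2\xi+e^{2\rho}=1+e^{2\rho}\cos^2\eta,
\]
and hence to $1+e^{2\rho}$. In particular, $F/(1+e^\rho)$ satisfies the bounds in Definition~\ref{def:model}(1), and $\Sch$ is smooth with bounded geometry.

Let $\Sch_0$ be the part of $\Sch$ over the open rhombus $\{0<\xi<\pi,\ 0<\eta<\pi\}$. It is the graph of
\[
 U=\log\sin\xi-\log\sin\eta,
\]
and its boundary consists of the four lines parallel to $\pr_\rho$ through the vertices of the rhombus. To check minimality, write $a=\cot\xi$ and $b=\cot\eta$, and let $\nabla^\perp U$ be the gradient rotated by a right angle. By \eqref{eq:xi-eta},
\[
 \Delta U+D^2U(\nabla^\perp U,\nabla^\perp U)
 =k^2(b^2-a^2)+k^2\bigl[(1+b^2)a^2-(1+a^2)b^2\bigr]=0 ,
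\]
which is the minimal surface equation. The same computation applies over the other rhombi, so $\Sch$ is minimal.

With $\nu=\nabla F/|\nabla F|$, translation in $\rho$ gives the Jacobi field
\[
 \omega=-\langle\nu,\pr_\rho\rangle=\frac{e^\rho\sin\eta}{|\nabla F|}=\frac{\sin\xi}{|\nabla F|}.
\]
It is positive on $\Sch_0$ and vanishes on $\pr\Sch_0$. The two formulas give $|\omega|\leq Ce^{-|\rho|}$ on $\Sch$, and interior estimates give the same bound for $|\nabla\omega|$. As in Lemma~\ref{lem:graph}, let $g$ be the derivative at $\ell=0$ of the mean curvature of $D_\ell\Sch$, where $D_\ell$ stretches the $x$-coordinate.

\begin{proposition}\label{prop:scherk}
Suppose that $\phi$ has bounded $C^2$ norm on the closure of $\Sch_0$, vanishes on $\pr\Sch_0$, and satisfies $J\phi+\ell g=0$ for some $\ell\in\R$. Then $\ell=0$ and $\phi$ is a multiple of $\omega$.
\end{proposition}

\begin{proof}
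\smallskip\noindent\emph{Step 1: The balancing formula.}
For small $t$, let $H_t$ and $\nu_t$ be the mean curvature and the unit normal of $D_t\Sch_0$. On this surface $\Delta\rho=H_t\langle\nu_t,\pr_\rho\rangle$. We integrate this identity over $\{|\rho|\leq R\}$ and let $R\to\infty$.

The four boundary lines contribute nothing, because their conormals are orthogonal to $\pr_\rho$. The section $\{\rho=R\}$ is given by $\sin\eta=e^{-R}\sin\xi$. It converges to the two sides $\eta=0,\pi$ of the stretched rhombus, and its conormal converges to $\pr_\rho$. Each of these sides has length $\frac\pi k\sqrt{\kappa^2+(1+t)^2}$. Likewise, the section $\{\rho=-R\}$ converges to the two sides $\xi=0,\pi$, each of length $\pi$, and its conormal converges to $-\pr_\rho$. Therefore
\[
 \int_{D_t\Sch_0}H_t\langle\nu_t,\pr_\rho\rangle=\frac{2\pi}{k}\sqrt{\kappa^2+(1+t)^2}-2\pi .
\]
We have $H_0=0$, $|H_t|\leq C|t|$ and $|\langle\nu_t,\pr_\rho\rangle|\leq Ce^{-|\rho|}$. Also, the area of $\Sch_0\cap\{j\leq\rho\leq j+1\}$ is bounded independently of $j$. Dividing by $t$ and using dominated convergence, we obtain
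\begin{equation}\label{eq:balancing}
 \int_{\Sch_0}g\,\omega=-\frac{2\pi}{k^2}\neq0 .
\end{equation}

Now multiply $J\phi+\ell g=0$ by $\omega$ and integrate by parts. There are no boundary terms, since $\phi$ and $\omega$ vanish on $\pr\Sch_0$ and $\omega$ decays exponentially. As $J\omega=0$, \eqref{eq:balancing} gives $\ell=0$.

\smallskip\noindent\emph{Step 2: The kernel.}
Now $J\phi=0$, so $\phi$ is smooth up to the boundary. By Hopf's lemma, $\omega$ vanishes exactly to first order on $\pr\Sch_0$. Hence $v=\phi/\omega$ is smooth up to the boundary, and $\dv(\omega^2\nabla v)=0$. Let $\chi(\rho)$ be a cutoff equal to $1$ for $|\rho|\leq R$ and to $0$ for $|\rho|\geq2R$, with $|\chi'|\leq2/R$. Multiplying by $\chi^2v$ and integrating gives
\[
 \int_{\Sch_0}\chi^2\omega^2|\nabla v|^2\leq4\int_{\Sch_0}\phi^2|\nabla\chi|^2\leq\frac CR .
\]
Letting $R\to\infty$ shows that $v$ is constant.
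\end{proof}

\subsection{The approximate solutions}

On $\R^4$, put $w=w_1+iw_2=e^{i\eta}\zeta$. Then $(w_1,w_2,s,x)$ are global coordinates, $|w|=r$, and $w$ is invariant under $\sigma_t$. For $d>0$, define
\begin{equation}\label{eq:fd}
 f_d=\frac{1}{1+e^{h-d}}\Bigl(\sin\xi-e^{h-d}\,\frac{w_2}{h}\Bigr),\qquad M_d=f_d^{-1}(0).
\end{equation}
For $m\in\Z$, let
\[
 R_m(\zeta,s,x)=\Bigl(\bar\zeta,\ -s-\frac{2\pi m\kappa}{k},\ \frac{2\pi m}{k}-x\Bigr).
\]
This isometry sends $(\xi,\eta,w)$ to $(2\pi m-\xi,-\eta,\bar w)$, so $f_d\circ R_m=-f_d$. Let $G$ be generated by the $\sigma_t$ and the $R_m$.

We record two facts about $G$. First, a point with $w_2=0$ and $\xi=m\pi$ is moved by some $\sigma_t$ to a point with $\eta=0$, and that point is fixed by $R_m$. Thus
\begin{equation}\label{eq:Z}
 \{w_2=0,\ \xi\in\pi\Z\}\subset Z .
\end{equation}
Second, $R_1R_0$ and $\sigma_{-2\pi}$ fix $\zeta$ and translate $(\xi,\eta)$ by $(2\pi,0)$ and $(0,2\pi)$ respectively. So every $G$-orbit contains a point with
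\begin{equation}\label{eq:normal-position}
 \zeta\geq0,\qquad (\xi,\eta)\in[0,2\pi]^2 .
\end{equation}

\begin{lemma}\label{lem:topology}
$M_d$ is diffeomorphic to $\R^3$.
\end{lemma}

\begin{proof}
The equation of $M_d$ is $w_2e^h/h=e^d\sin\xi$, where $h=\sqrt{1+w_1^2+w_2^2}$. The left side tends to $\pm\infty$ as $w_2\to\pm\infty$, and
\[
 \frac{\pr}{\pr w_2}\Bigl(\frac{w_2e^h}{h}\Bigr)=\frac{e^h}{h}\Bigl(1+\frac{w_2^2(h-1)}{h^2}\Bigr)>0 .
\]
So $M_d$ is the graph of a smooth function $w_2$ of $(w_1,s,x)\in\R^3$.
\end{proof}

\begin{lemma}\label{lem:limits}
Let $d_j\to\infty$, and let $p_j\in M_{d_j}$ satisfy \eqref{eq:normal-position}. After passing to a subsequence, one of the following holds, with smooth convergence on compact sets.
\begin{enumerate}
\item[(a)] $r(p_j)-d_j$ is bounded, and $f_{d_j}(d_j+\rho+iy,s,x)\to F(\rho,s,x)/(1+e^\rho)$.
\item[(b)] $r(p_j)-d_j\to+\infty$, and $f_{d_j}(r(p_j)+\zeta,s,x)\to-\sin\eta$.
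\item[(c)] $r(p_j)-d_j\to-\infty$, and $f_{d_j}(r(p_j)+\zeta,s,x)\to\sin\xi$.
\end{enumerate}
For all sufficiently large $d$, the triples $(f_d,G,\varepsilon)$ form a uniform family of models, and
\begin{equation}\label{eq:small-H}
 \|\Phi_d(0,0)\|_{Y_d}\to0\qquad\text{as }d\to\infty .
\end{equation}
In cases (b) and (c), a subsequence of $p_j$ is flat. For each fixed large $d$, the operator $J_d:X_d\to Y_d$ is Fredholm of index zero.
\end{lemma}

\begin{proof}
Write
\[
 f_d=(1-\tau)\sin\xi-\tau\,\im\bigl(e^{i\eta}\zeta/h\bigr),\qquad \tau=\frac{e^{h-d}}{1+e^{h-d}} .
\]
The derivatives of $h$ of positive order are bounded, and so are $\zeta/h$ and all of its derivatives. Hence $f_d$ is bounded in every $C^m$ norm, independently of $d$. If $r(p_j)\to\infty$, then $\zeta/h\to1$ on balls of fixed radius about $p_j$. In case (a), $h-d_j\to\rho$. In case (b), $\tau\to1$. In case (c), $\tau\to0$. This proves the three limits.

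Each limit function has $0$ as a regular value. Its zero set is $\Sch\times\R$ or a union of parallel hyperplanes, and so it is minimal. The sequence $(d_j,p_j)$ was arbitrary up to the action of $G$. Arguing by contradiction, we conclude that $|\nabla f_d|$ has a uniform positive lower bound on $M_d$ for large $d$. In the same way, the mean curvature of $M_d$ and its gradient tend to zero uniformly. This proves \eqref{eq:small-H}.

In case (b), the limit hyperplane through $p_j$ is $\{\eta=m\pi\}$ for some $m$. Let $z_j$ be the point with $\zeta=r(p_j)$, $\eta=m\pi$ and $\xi=0$. In case (c), the limit hyperplane is $\{\xi=m\pi\}$, and we let $z_j$ be the point with $\zeta=r(p_j)$, $\xi=m\pi$ and $\eta=0$. In both cases $z_j\in Z$ by \eqref{eq:Z}, and a subsequence of $p_j$ is flat.

The argument for case (b) also applies when $d$ is fixed and $r(p_j)\to\infty$. Together with \eqref{eq:normal-position}, this verifies the hypotheses of Proposition~\ref{prop:fredholm}.
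\end{proof}

\section{Construction of \texorpdfstring{$\Sigma_d$}{the minimal hypersurfaces} for large \texorpdfstring{$d$}{d}}\label{sec:exact}

Let $q_d$ be the point of $M_d$ with $\zeta>0$ and $\xi=\eta=\pi/2$. Its radius is the unique solution of $re^{h-d}=h$, so $r(q_d)-d\to0$. Thus $q_d-(d,0,0)$ converges to $(q,0)\in\Sch\times\R$, where $q$ is the point of $\Sch_0$ over the center of the rhombus. Note that $\omega(q)=1$. Define
\[
 \mathcal L_d:X_d\times\R\to Y_d\times\R,\qquad \mathcal L_d(\phi,\ell)=\bigl(J_d\phi+\ell g_d,\ \phi(q_d)\bigr).
\]

\begin{proposition}\label{prop:inverse}
For all sufficiently large $d$, the operator $\mathcal L_d$ is invertible, and the norm of its inverse is bounded independently of $d$.
\end{proposition}

\begin{proof}
The operator $\mathcal L_d$ differs from $J_d\oplus0$ by an operator of finite rank. By Lemma~\ref{lem:limits}, it is Fredholm of index zero. So it suffices to prove
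\[
 \|\phi\|_{X_d}+|\ell|\leq C\,\|\mathcal L_d(\phi,\ell)\|
\]
for all large $d$. Suppose this fails. Then there are $d_j\to\infty$ and $(\phi_j,\ell_j)$ with
\begin{equation}\label{eq:contradiction}
 \|\phi_j\|_{X_{d_j}}+|\ell_j|=1,\qquad \mathcal L_{d_j}(\phi_j,\ell_j)\to0 .
\end{equation}

\smallskip\noindent\emph{Step 1: The Scherk region.}
Use the coordinates $\zeta=d_j+\rho+iy$. By Lemma~\ref{lem:limits}(a), $M_{d_j}$ converges to $\Sch\times\R_y$. After passing to a subsequence, $\ell_j\to\ell$ and $\phi_j$ converges in $C^2_{\mathrm{loc}}$ to a function $\phi$ on $\Sch\times\R$ with bounded $C^2$ norm.

For fixed $t$, the screw motions $\sigma_{t/d_j}$ converge to the translation $y\mapsto y+t$. Hence $\phi$ does not depend on $y$, and we regard it as a function on $\Sch$. By \eqref{eq:Z}, $\phi_j$ vanishes where $\zeta$ is real and $\xi,\eta\in\pi\Z$. So $\phi$ vanishes on $\pr\Sch_0$. Since $g_d$ is a universal function of the normal and the second fundamental form, \eqref{eq:contradiction} gives
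\[
 J\phi+\ell g=0\ \text{ on }\Sch,\qquad \phi(q)=0 .
\]
By Proposition~\ref{prop:scherk}, $\ell=0$ and $\phi$ is a multiple of $\omega$ on $\Sch_0$. As $\omega(q)=1$, this multiple is zero.

Modulo translations by $2\pi$ in $\xi$ and $\eta$, the surface $\Sch$ is the union of the closure of $\Sch_0$ and its image under $(\xi,\eta)\mapsto(-\xi,-\eta)$. These maps are induced by elements of $G$. Therefore $\phi=0$ on all of $\Sch$.

\smallskip\noindent\emph{Step 2: The flat regions.}
By Step 1, $\ell_j\to0$. The functions $g_d$ are uniformly bounded in $Y_d$, so $\|J_{d_j}\phi_j\|_{Y_{d_j}}\to0$, while $\|\phi_j\|_{X_{d_j}}\to1$. The Schauder estimates now give points $p_j\in M_{d_j}$ with
\[
 |\phi_j(p_j)|\geq c>0 .
\]
We may assume that $p_j$ satisfies \eqref{eq:normal-position}, and we apply Lemma~\ref{lem:limits}. Case (a) contradicts Step 1. In cases (b) and (c), a subsequence of $p_j$ is flat, which contradicts Lemma~\ref{lem:flat}.
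\end{proof}

\begin{proposition}\label{prop:solution}
For all sufficiently large $d$ there is $(\phi_d,\ell_d)\in X_d\times\R$ with $\Phi_d(\phi_d,\ell_d)=0$, and
\begin{equation}\label{eq:small-solution}
 \|\phi_d\|_{X_d}+|\ell_d|\to0\qquad\text{as }d\to\infty .
\end{equation}
\end{proposition}

\begin{proof}
Put $e_d=\|\Phi_d(0,0)\|_{Y_d}$, and write
\[
 \Phi_d(\phi,\ell)=\Phi_d(0,0)+J_d\phi+\ell g_d+N_d(\phi,\ell).
\]
By Lemma~\ref{lem:graph}, $N_d(0,0)=0$, and $N_d$ has Lipschitz constant at most $C_1\delta$ on the ball of radius $\delta$, for small $\delta$. Let $C_0$ bound the norm of $\mathcal L_d^{-1}$. By \eqref{eq:small-H}, $4C_0^2C_1e_d\leq1$ for large $d$. Then the map
\[
 (\phi,\ell)\longmapsto-\mathcal L_d^{-1}\bigl(\Phi_d(0,0)+N_d(\phi,\ell),\ 0\bigr)
\]
sends the closed ball of radius $2C_0e_d$ into itself and has Lipschitz constant at most $\frac12$ there. Its fixed point is the required solution.
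\end{proof}

\section{Limits of \texorpdfstring{$\Sigma_d$}{the minimal hypersurfaces} as \texorpdfstring{$d\to\infty$}{d tends to infinity}}\label{sec:limits}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Set $\Sigma_d=\Sigma(\phi_d,\ell_d)$. By Lemmas~\ref{lem:graph} and \ref{lem:topology} and Proposition~\ref{prop:solution}, it is a complete, properly embedded, screw-invariant minimal hypersurface diffeomorphic to $\R^3$, and its curvature is uniformly bounded.

\smallskip\noindent\emph{Step 1: The limit at the scale of the curvature.}
By Lemma~\ref{lem:limits}(a) and \eqref{eq:small-solution}, the translates $\Sigma_d-(d,0,0)$ converge to $\Sch\times\R$ in $C^2$ on compact sets, with multiplicity one. Elliptic regularity improves this to smooth convergence. This proves (1).

\smallskip\noindent\emph{Step 2: The two foliations.}
Fix $\delta\in(0,\frac14)$. By Lemma~\ref{lem:limits}(b),(c) and \eqref{eq:small-solution}, there are numbers $\epsilon_d\to0$ such that the unit normal of $\Sigma_d$ is within $\epsilon_d$ of
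\[
 \pm\frac{\nabla\xi}{k}\ \text{ on }\{r\leq(1-\delta)d\},\qquad
 \pm\frac{\nabla\eta}{k}\ \text{ on }\{r\geq(1+\delta)d\}.
\]
The level sets of $\xi$ and $\eta$ are the hyperplanes named in (2).

Let $p\in\Sigma_d$ satisfy $|r(p)-d|\geq2\delta d$. On the intrinsic ball of radius $\delta d$ about $p$, the normal stays within $\epsilon_d$ of one constant vector. So a neighborhood of $p$ is a minimal graph, with gradient at most $2\epsilon_d$, over a ball of radius $\delta d/2$ centered at the projection of $p$. The interior estimates for the minimal surface equation give
\[
 |A|(p)\leq\frac{C\epsilon_d}{\delta d}.
\]
Hence the second fundamental form of $d^{-1}\Sigma_d$ tends to zero uniformly on $\{|r-1|\geq2\delta\}$.

Since $\phi_d$ vanishes on $Z$, the hypersurface $\Sigma_d$ contains $D_{\ell_d}Z$. By \eqref{eq:Z}, this set can be reached from any point of $\R^4$ by bounded changes of $x$ and $s$. So $d^{-1}\Sigma_d$ becomes dense. This proves (2).

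\smallskip\noindent\emph{Step 3: The blow-up set.}
At the center of the rhombus, $D^2U=\nabla\eta\otimes\nabla\eta-\nabla\xi\otimes\nabla\xi\neq0$, so $\Sch$ has nonzero curvature at $q$. By Step 1, there is $c>0$ such that $|A|\geq c$ at the point of $\Sigma_d$ corresponding to $q_d$, for all large $d$. The same bound holds on the orbit of this point under $D_{\ell_d}GD_{\ell_d}^{-1}$. By \eqref{eq:normal-position}, this orbit passes within a bounded distance of every point of $\{r=d\}$. After rescaling, every point of $\{r=1\}$ lies within distance $C/d$ of a point of $d^{-1}\Sigma_d$ at which $|A|\geq cd$. This proves (3).
\end{proof}

\begin{remark}
For large $d$, the hypersurface $\Sigma_d$ does not split off a line. Its normals include vectors close to $\pm\nabla\xi/k$ and $\pm\nabla\eta/k$. Along the screw orbit of the point corresponding to $q_d$, they also include vectors close to $\pm(e^{it},0,0)$ for every $t$. These vectors span $\R^4$.
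\end{remark}

\begin{remark}
The Euclidean factor is essential. In $\R^3$, the maximum principle forces each component of the intersection of a properly embedded minimal disk with a ball to be simply connected, so no limit can have handles. For a minimal hypersurface in $\R^4$, the same argument only controls homology in degree two. Theorem~\ref{thm:main}(1) shows that homology in degree one is unrestricted in size: the loops of $\Sch\times\R$ appear in $\Sigma_d$ at bounded scales, and they become contractible only at much larger scales.
\end{remark}

\end{document}
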